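\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}{Corollary}[athm]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\fAlg}{\mathrm{Alg}^{\mathrm{fr}}}
\newcommand{\Calc}{\mathrm{Calc}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Mfld}{\mathrm{Mfld}}
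\newcommand{\Psh}{\mathrm{Psh}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Hom}{\underline{\mathrm{Hom}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{The cyclic Deligne conjecture for $\E_n$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cyclic Deligne conjecture in every dimension: the centre of a Calabi--Yau framed $\E_n$-algebra is a framed $\E_{n+1}$-algebra. This holds in any presentably symmetric monoidal $\infty$-category, for Calabi--Yau structures of smooth or proper type, with or without orientations. We deduce it from a universal property of framed $\E_{n+1}$-algebras: they form a coreflective subcategory of an $\infty$-category of pointed calculi. As a corollary, the centre is the final framed $\E_{n+1}$-algebra that acts compatibly with the Calabi--Yau structure.
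\end{abstract}
\maketitle

\section{Introduction}

The centre $Z(A)$ of an $\E_n$-algebra $A$, also called its higher Hochschild cohomology, is an $\E_{n+1}$-algebra. For $n=1$ this is Deligne's conjecture. The general statement was proposed by Kontsevich \cite{Kon} and proved in \cite{HKV,HA,Fra,Tho}. One thinks of $A$ as the observables on the boundary of an $(n+1)$-dimensional field theory, and of $Z(A)$ as the local operators in the interior. In an oriented theory local operators can be rotated, so $Z(A)$ should then be an algebra over the \emph{framed} little $(n+1)$-disks operad. The datum expected to achieve this is a Calabi--Yau structure, that is, a nondegenerate $SO(n+1)$-invariant trace or cotrace on the factorization homology $\int_{S^n}A$. We call this prediction the \emph{cyclic Deligne conjecture for $\E_n$-algebras}.

For $n=1$ the conjecture is a theorem. It was proved for Frobenius and cyclic $A_\infty$-algebras in \cite{TZ,Cos,Kau,KS}, and for smooth, proper and relative Calabi--Yau categories by Brav--Rozenblyum \cite{BR}. Barkan, Steinebrunner and Zhang \cite{BSZ} lifted Costello's field theory to the level of spaces. For $n\ge2$ we know of no proof. Horel \cite{Hor} constructs an action of the centre on factorization homology, and for $\E_\infty$-Frobenius algebras Bianchi and Zhang \cite{BZ} construct operations on all factorization homologies, parametrised by graph cobordisms. The difficulty in general is that $Z(A)$ has a product but only an $SO(n)$-symmetry, while $\int_{S^n}A$ has an $SO(n+1)$-symmetry but no product.

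The goal of this article is to prove the conjecture for all $n$. Our strategy resembles that of \cite{BZ}, which is adapted from \cite{BSZ} and credited there to Steinebrunner. One does not write down any operation. Instead one obtains the operations from a universal property, which can be tested on a dense subcategory. For the universal algebra, which lives in a presheaf category, the test becomes a statement about finite configurations of points.

We first fix some terminology. Throughout, $n\ge1$ and $\V$ is a presentably symmetric monoidal $\infty$-category. We treat two cases at once:
\[
(G,H)=(SO(n+1),SO(n))\qqu\text{or}\qquad (G,H)=(O(n+1),O(n)).
\]
In the first case all manifolds and embeddings are oriented. A \emph{framed $\E_k$-algebra} is a symmetric monoidal functor $\Disk_k\to\V$, so disks may be rotated; these form an $\infty$-category $\fAlg_k(\V)$. For $A\in\fAlg_n(\V)$ the object $\int_{S^n}A$ carries a $G$-action. Cutting the sphere along the equator gives
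\[
\int_{S^n}A\simeq A_-\otimes_RA_+,\qquad R:=\int_{S^{n-1}\times\R}A,
\]
where the right $R$-module $A_-$ and the left $R$-module $A_+$ are the values of $A$ on the two hemispheres.

\begin{definition}\label{defn:CY}
Let $A\in\fAlg_n(\V)$, and let $L$ be an invertible object of $\V$ with a $G$-action.
\begin{itemize}
\item A \emph{left Calabi--Yau structure} is an equivariant map $\eta\colon L\to\int_{S^n}A$ such that, for every left $R$-module $P$, the map
\[
L\otimes\Hom_R(A_+,P)\to A_-\otimes_RP,\qquad f\mapsto(1\otimes f)\eta,
\]
is an equivalence.
\item A \emph{right Calabi--Yau structure} is an equivariant map $\tau\colon\int_{S^n}A\to L$ whose adjoint $A_+\to\Hom(A_-,L)$ is an equivalence.
\end{itemize}
\end{definition}

For $n=1$, with $\V$ the derived category of a field and $L$ a shift of the unit, these are the usual smooth and proper Calabi--Yau structures \cite{BD}. Every $\E_\infty$-Frobenius algebra is right Calabi--Yau for all $n$, through the map $\int_{S^n}A\to A\to\one$.

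Write $\Alg_{n,1}(\V):=\Alg(\fAlg_n(\V))$ for the $\infty$-category of associative algebras in framed $\E_n$-algebras. The centre $Z(A)$ is naturally an object of it. Taking products with an interval gives a forgetful functor $r\colon\fAlg_{n+1}(\V)\to\Alg_{n,1}(\V)$, which keeps the $\E_{n+1}$-structure and remembers only the rotations in $H$.

\begin{athm}\label{thm:A}
A left or right Calabi--Yau structure on $A\in\fAlg_n(\V)$ determines a framed $\E_{n+1}$-algebra $\fZ(A)$ and an equivalence $r\fZ(A)\simeq Z(A)$. In the left case, the underlying $G$-object of $\fZ(A)$ is $L^{-1}\otimes\int_{S^n}A$. In the right case it is $\Hom(\int_{S^n}A,L)$, with the action conjugated by a reflection.
\end{athm}

A version for relative Calabi--Yau structures is Theorem \ref{thm:relative}. The following application concerns algebras that are in general neither commutative nor dualizable.

\begin{acor}\label{cor:A}
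Let $k$ be an $\E_\infty$-ring spectrum, and let $X$ be a pointed, $n$-connected, $k$-oriented Poincar\'e duality space of dimension $m$. Then $\Sigma^{-m}k\otimes\Map(S^n,X)$ is a framed $\E_{n+1}$-algebra, on which $O(n+1)$ acts through the sphere. Its underlying $\E_{n+1}$-algebra is the centre of $k\otimes\Omega^nX$.
\end{acor}

This combines two known features of sphere spaces: the framed operations of Sullivan and Voronov in homology \cite{CV}, and the description as a centre \cite{Hu,GTZ}. Spectrum-level operations on mapping spaces are also constructed in \cite{Bia}.

\begin{remark}
The cobordism hypothesis \cite{Lur} predicts Theorem \ref{thm:A} when $A$ is fully dualizable in the higher Morita category. This imposes $n+1$ separate dualizability conditions on $A$, see \cite[Remark 4.1.27]{Lur} and \cite{SSS}. We use neither the cobordism hypothesis nor full dualizability. Our notion of nondegeneracy is, however, modelled on Lurie's inductive formulation \cite[Section 3.1]{Lur}.
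\end{remark}

Theorem \ref{thm:A} follows from a description of framed algebras that makes no reference to centres. For $Z\in\Alg_{n,1}(\V)$, the object $U(Z):=\int_{S^n}Z$ is an associative algebra with a $G$-action.

\begin{definition}\label{defn:calc}
A \emph{pointed calculus} is a triple $T=(Z,N,\eta)$, where $Z\in\Alg_{n,1}(\V)$, $N$ is a $G$-equivariant left $U(Z)$-module, and $\eta\colon\one\to N$ is an equivariant map. These form an $\infty$-category $\Calc(\V)$. Including the northern hemisphere and then acting on $\eta$ gives an $H$-equivariant \emph{cap product}
\[
c_T\colon Z\to U(Z)\to N.
\]
We call $T$ \emph{nondegenerate} if $c_T$ is an equivalence.
\end{definition}

A ball is a module over its collar, so every framed $\E_{n+1}$-algebra $B$ gives a pointed calculus $\Phi(B)=(rB,B,1)$.

\begin{athm}\label{thm:B}
The functor $\Phi\colon\fAlg_{n+1}(\V)\to\Calc(\V)$ is fully faithful, and its essential image consists of the nondegenerate pointed calculi. It has a right adjoint $\Psi$, given on underlying $G$-objects by
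\[
\Psi(Z,N,\eta)\simeq N\times_{\coind_H^GN}\coind_H^GZ.
\]
\end{athm}

In particular, the space of framed structures on a given $Z$ is the space of nondegenerate pairs $(N,\eta)$.

\begin{remark}
In homology and for $n=1$, the passage from a calculus with a duality element to a Batalin--Vilkovisky algebra is due to Ginzburg \cite{Gin} and Lambre \cite{Lam}. The closest earlier chain-level result is that of \cite{BR}, again for $n=1$. The picture behind Theorem \ref{thm:B} is the known description of modules as factorization algebras on a pointed disk \cite{Gi,AFT}. Our main computation, Lemma \ref{lem:pushout}, is an unstable and equivariant form of the free case of Francis's cofibre sequence \cite[Theorem 2.26]{Fra}.
\end{remark}

Finally we characterise $\fZ(A)$. The result is a cyclic analogue of Kontsevich's Swiss cheese conjecture \cite{Kon,Tho}. For $B\in\fAlg_{n+1}(\V)$, let $\overline B$ be its mirror image, obtained by reversing orientations. It is a right $U(rB)$-module.

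\begin{athm}\label{thm:C}
Let $A$ be as in Theorem \ref{thm:A}, and let $B\in\fAlg_{n+1}(\V)$. Then $\Map(B,\fZ(A))$ is naturally equivalent to the space of left actions of $rB$ on $A$ in $\fAlg_n(\V)$ together with
\begin{itemize}
\item in the left case, an extension of $\eta$ to an equivariant $U(rB)$-linear map $L\otimes B\to\int_{S^n}A$;
\item in the right case, an extension of $\tau$ to an equivariant map $\overline B\otimes_{U(rB)}\int_{S^n}A\to L$.
\end{itemize}
\end{athm}

The last tensor product is the factorization homology of a closed ball, with $B$ in the interior and $A$ on the boundary.

\begin{remark}
We do not compare our operations with those of \cite{BR}, \cite{BZ} or \cite{Bia} in the cases where both are defined. We also do not claim that framed little disks give \emph{all} natural operations on the centre.
\end{remark}

\section{Recollections}

We collect the facts about factorization homology, free algebras and centres that we will use.

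\begin{notation}
Put $d=n+1$. Manifolds are smooth and are interiors of compact manifolds. We write $\Mfld_k$ for the symmetric monoidal $\infty$-category of $k$-manifolds and embeddings, and $\Disk_k$ for the full subcategory of finite disjoint unions of open disks. Let $D\subset\R^d$ be the open unit ball and put $S:=S^n\times(0,1)$. The automorphism groups of $D\in\Disk_d$ and $\R^n\in\Disk_n$ are $G$ and $H$.

We regard $H$ as the stabiliser of the north pole of $S^n$. We fix an $H$-equivariant embedding $e\colon\R^n\to S^n$ onto the northern hemisphere, whose derivative at the origin is the identity. The restriction functor $\res\colon\V^{BG}\to\V^{BH}$ has a left adjoint $\ind$ and a right adjoint $\coind$. We write $\Map_G$ and $\Map_H$ for the mapping spaces of these two $\infty$-categories, and often omit $\res$.
\end{notation}

\begin{theorem}[{\cite[Section 3]{AF}, \cite[Section 5.5]{HA}}]\label{thm:FH}\leavevmode
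\begin{enumerate}
\item For $A\in\fAlg_k(\V)$, the left Kan extension $M\mapsto\int_MA=\colim_{(\Disk_k)_{/M}}A$ is a symmetric monoidal functor $\Mfld_k\to\V$. The indexing $\infty$-category is sifted. Hence $A\mapsto\int_MA$ is symmetric monoidal and preserves sifted colimits.
\item For $B\in\fAlg_d(\V)$, the canonical map
\[
\colim_{O\in(\Disk_n)_{/S^n}}B(O\times(0,1))\to\int_SB
\]
is an equivalence.
\item For $A\in\fAlg_n(\V)$ there is an excision equivalence $\int_{S^n}A\simeq A_-\otimes_RA_+$, which is natural and symmetric monoidal in $A$.
\end{enumerate}
\end{theorem}

By (1), the functor $\int_{S^n}\colon\fAlg_n(\V)\to\V^{BG}$ takes algebras to algebras and modules to modules. This defines $U(Z)$. Equivalently, we may regard $Z$ as a framed $\E_n$-algebra in $\Alg(\V)$ and take factorization homology there.

The $\infty$-category $\fAlg_d(\V)$ is presentable. The functor $\fAlg_d(\V)\to\V^{BG}$ given by $B\mapsto B(D)$ is monadic and preserves sifted colimits. By \cite[Sections 3.1.3 and 3.2.3]{HA}, its left adjoint is
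\begin{equation}\label{eq:free}
\Free(W)(O)\simeq\coprod_{k\ge0}\Emb(\sqcup_kD,O)\otimes_{\Sigma_k\wr G}W^{\otimes k},\qquad O\in\Disk_d.
\end{equation}
We have $\Emb(\sqcup_kD,D)\simeq\Conf_k(D)\times G^k$, so the underlying $\E_d$-algebra of $\Free(W)$ is free on $W$.

We also use two equivalences that are compatible with the forgetful functors:
\begin{equation}\label{eq:Dunn}
\fAlg_n(\V)\simeq\Alg_{\E_n}(\V)^{hH},\qquad \Alg_{\E_d}(\V)\simeq\Alg(\Alg_{\E_n}(\V)).
\end{equation}
The first is symmetric monoidal \cite[Section 5.4.2]{HA}. The second is Dunn additivity \cite[Theorem 5.1.2.2]{HA}, and is induced by taking products of cubes.

\begin{theorem}[{\cite[Corollary 5.3.1.15 and Theorem 5.3.1.30]{HA}, \cite[Proposition 3.16]{Fra}}]\label{thm:centre}
Let $A$ be an $\E_n$-algebra in $\V$. The $\infty$-category of associative algebras in $\Alg_{\E_n}(\V)$ equipped with a left action on $A$ has a final object $Z(A)$. The action $a\colon Z(A)\otimes A\to A$ is a map of $\E_n$-algebras under $A$, and hence a map of $R$-modules. It induces an equivalence $Z(A)\simeq\Hom_R(A_+,A_+)$.
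\end{theorem}

If $A$ is framed, then $H$ acts on this $\infty$-category of actions. A final object is canonically a fixed point, and it remains final among fixed points. By \eqref{eq:Dunn} we obtain $Z(A)\in\Alg_{n,1}(\V)$, together with natural equivalences
\begin{equation}\label{eq:actions}
\Map_{\Alg_{n,1}(\V)}(Z',Z(A))\simeq\{\text{left actions of $Z'$ on $A$ in }\fAlg_n(\V)\}.
\end{equation}

\section{Canonical extensions and the universal property of framed algebras}

In this section we construct $\Phi$ and compute the maps from $\Phi(B)$ to an arbitrary pointed calculus when $B$ is free. Theorem \ref{thm:B} then follows by resolving an arbitrary algebra by free ones.

\subsection{The calculus of a framed algebra}

Let $\mathcal I$ be the following topological operad with the two colours $(0,1)$ and $[0,1)$. An operation is a family of increasing affine embeddings with disjoint images, where $[0,1)$ may only be embedded into $[0,1)$, by a map $t\mapsto at$. The spaces of operations have contractible components, indexed by the orderings of the open intervals. An $\mathcal I$-algebra is therefore an associative algebra together with a left module and a map from the unit to that module. Our convention is that intervals further from $0$ are written further to the left.

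The pair $(S,D)$ is an $\mathcal I$-algebra in $\Mfld_d$. The operations are built from the embeddings
\begin{align*}
S&\to S,&(v,t)&\mapsto(v,b+at),\\
S&\to D,&(v,t)&\mapsto(b+at)v,\\
D&\to D,&x&\mapsto ax.
\end{align*}
These compose strictly and commute with $G$, so $(S,D)$ is an $\mathcal I$-algebra in $\Mfld_d^{BG}$. We orient $S^n$ so that the embedding $j\colon S\to D$, $j(v,t)=tv$, preserves orientations.

In the same way, $M\mapsto M\times(0,1)$ is a symmetric monoidal functor $\Mfld_n\to\Alg(\Mfld_d)$. For $B\in\fAlg_d(\V)$ we define $rB$ by $O\mapsto B(O\times(0,1))$. The functor $M\mapsto\int_{M\times(0,1)}B\in\Alg(\V)$ extends $rB$, so it receives a map from the left Kan extension of $rB$. By Theorem \ref{thm:FH}(2), this map gives an equivalence of equivariant algebras
\[
U(rB)\simeq\int_SB.
\]
Applying $\int_{(-)}B$ to $(S,D)$ thus produces a pointed calculus $\Phi(B)=(rB,B(D),1)$, naturally in $B$.

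The cap product of $\Phi(B)$ is induced by the $H$-equivariant embedding
\[
j\circ(e\times\mathrm{id})\colon\R^n\times(0,1)\to D
\]
of one disk into another. So $\Phi(B)$ is nondegenerate. From now on we write $B$ for $B(D)$, and we use the cap product to identify the underlying $H$-object of $rB$ with $\res B$.

The main step towards Theorem \ref{thm:B} is the following computation.

\begin{proposition}\label{prop:maps}
For $W\in\V^{BG}$ and $T=(Z,N,\eta)\in\Calc(\V)$, restriction to the generators gives a natural pullback square
\[
\begin{tikzcd}[row sep=14pt]
\Map_{\Calc(\V)}(\Phi\Free(W),T)\ar[r]\ar[d]&\Map_G(W,N)\ar[d,"\res"]\\
\Map_H(W,Z)\ar[r,"c_T"]&\Map_H(W,N).
\end{tikzcd}
\]
\end{proposition}

We prepare the proof with three lemmas.

\begin{lemma}\label{lem:free}
For $Z\in\Alg_{n,1}(\V)$, restriction to the generators is an equivalence
\[
\Map_{\Alg_{n,1}(\V)}(r\Free(W),Z)\to\Map_H(W,Z).
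\]
\end{lemma}
\begin{proof}
By \eqref{eq:Dunn}, this map is obtained by taking $H$-fixed points from the map
\[
\Map_{\Alg_{\E_d}(\V)}(\Free(W),Z)\to\Map_\V(W,Z).
\]
The latter is an equivalence because $\Free(W)$ is free on $W$ as an $\E_d$-algebra.
\end{proof}

For an interval $I\subseteq[0,1)$ put $D_I:=\{x\in D:|x|\in I\}$. For a finite set $K$, let $\Conf_K(M)$ be the space of injections $K\to M$.

\begin{lemma}\label{lem:conf}
For every finite set $K$, the following square is a homotopy pushout:
\[
\begin{tikzcd}[row sep=14pt,column sep=14pt]
\coprod_{i\in K}\Conf_{K\setminus i}(D_{(1/2,1)})\times D_{(0,1/2)}\ar[r]\ar[d]&
\coprod_{i\in K}\Conf_{K\setminus i}(D_{(1/2,1)})\times D_{[0,1/2)}\ar[d]\\
\Conf_K(D\setminus0)\ar[r]&\Conf_K(D).
\end{tikzcd}
\]
\end{lemma}
\begin{proof}
Put $C:=\Conf_K(D\setminus0)$. Let $O_i\subseteq\Conf_K(D)$ be the open set where $|x_i|<|x_l|$ for all $l\ne i$. The $O_i$ are pairwise disjoint. Together with $C$ they cover $\Conf_K(D)$, since a configuration with $x_i=0$ lies in $O_i$. Hence $\Conf_K(D)$ is the homotopy pushout of
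\[
C\leftarrow\coprod_i(O_i\cap C)\to\coprod_iO_i.
\]
The $i$-th summands in the top row of the square are subspaces of $O_i\cap C$ and of $O_i$. It remains to see that these two inclusions are weak equivalences.

Forgetting $x_i$ exhibits $O_i$ as a trivial bundle over $\Conf_{K\setminus i}(D\setminus0)$. Its fibre is the open ball of radius $\min_{l\ne i}|x_l|$, or of radius $1$ if $K=\{i\}$. The subspace $O_i\cap C$ is the corresponding bundle of punctured balls. Both inclusions cover the equivalence
\[
\Conf_{K\setminus i}(D_{(1/2,1)})\to\Conf_{K\setminus i}(D\setminus0).
\]
On fibres they are inclusions of concentric balls, or of concentric punctured balls, so they are weak equivalences.
\end{proof}

Now let $B=\Free(W)$ and $U=U(rB)$. The $H$-equivariant map $W\to rB\to U$ induced by $e$ has an adjoint $\ind\res W\to U$. Its composite with $j\colon U\to B$ is adjoint to the inclusion of the generators, by our identification of $rB$ with $\res B$. We obtain the commutative square in $\V^{BG}$ on the left below, whose top map is the counit. Extending it $U$-linearly gives the square of equivariant $U$-modules on the right.
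\begin{equation}\label{eq:squares}
\begin{tikzcd}[row sep=14pt]
\ind\res W\ar[r]\ar[d]&W\ar[d]&&U\otimes\ind\res W\ar[r]\ar[d]&U\otimes W\ar[d]\\
U\ar[r,"j"]&B&&U\ar[r,"j"]&B
\end{tikzcd}
\end{equation}

\begin{lemma}\label{lem:pushout}
The right square in \eqref{eq:squares} is a pushout.
\end{lemma}

This lemma plays the part that the colimit formula for morphism spaces plays in \cite[Section 3]{BZ}. As there, we evaluate the universal algebra on finite sets.

\begin{proof}
The core $\Disk_d^\simeq\simeq\coprod_kB(\Sigma_k\wr G)$ is the free symmetric monoidal $\infty$-category on $BG$. So $W$ is the image of the $G$-object represented by $D$ under a colimit-preserving symmetric monoidal functor $\Psh(\Disk_d^\simeq)\to\V$, where presheaves carry the Day convolution \cite[Corollary 4.8.1.12]{HA}. Such a functor preserves free algebras, factorization homology, induction and pushouts. We may therefore assume that $\V=\Psh(\Disk_d^\simeq)$ and that $W$ is represented by $D$. Pushouts of equivariant modules are detected on underlying presheaves, so it suffices to check the claim after evaluating at $\sqcup_KD$ for each finite set $K$.

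For a $d$-manifold $M$, let $E_M$ be the presheaf $\Emb(-,M)$. By \eqref{eq:free} we have $B(O)\simeq E_O$ for $O\in\Disk_d$. The restricted Yoneda functor $\Mfld_d\to\Psh(\Disk_d)$ is left Kan extended from $\Disk_d$, and restriction to the core preserves colimits. Hence
\[
\int_MB\simeq E_M,
\]
naturally in $M$. The monoidal structure $E_M\otimes E_{M'}\simeq E_{M\sqcup M'}$ sorts the embedded disks according to the summand in which they land. In particular $U\simeq E_S$ and $B\simeq E_D$.

The presheaf $W$ is the part of $E_D$ supported on a single disk. The presheaf $\ind\res W$ is also supported on a single disk, where its value is $G\times_HG$. The frame bundle of $S^n$ is $G\to G/H$, so the map $G\times_HG\to\Emb(D,S)$ is an equivalence. Thus the left square in \eqref{eq:squares} is the inclusion of the one-disk part of $j\colon E_S\to E_D$.

It follows that the right square is obtained from the left square of manifolds below. One applies $E_{(-)}$ and keeps, in the top row, the components with exactly one disk in the second summand.
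\[
\begin{tikzcd}[row sep=14pt,column sep=14pt]
S\sqcup S\ar[r,"1\sqcup j"]\ar[d]&S\sqcup D\ar[d]&&
D_{(1/2,1)}\sqcup D_{(0,1/2)}\ar[r]\ar[d]&D_{(1/2,1)}\sqcup D_{[0,1/2)}\ar[d]\\
S\ar[r,"j"]&D&&D\setminus0\ar[r]&D
\end{tikzcd}
\]
The vertical maps on the left are the multiplication and the action. All maps in that square, and the homotopy filling it, come from the operad $\mathcal I$, whose spaces of operations have contractible components. We may therefore replace it by the strictly commuting square of inclusions on the right.

For an open subset $M\subseteq D$, recording centres and derivatives gives an equivalence $\Emb(\sqcup_KD,M)\simeq\Conf_K(M)\times G^K$, compatibly with inclusions. So the value of our square at $\sqcup_KD$ is the product of $G^K$ with the square of Lemma \ref{lem:conf}. It is a pushout.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maps}]
The square commutes because the cap product is natural in the pointed calculus. We compare the fibres of its vertical maps. By Lemma \ref{lem:free}, a point of $\Map_H(W,Z)$ is a map $f\colon rB\to Z$ in $\Alg_{n,1}(\V)$. Regard $N$ as a $U$-module through $f$.

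The fibre of the left vertical map over $f$ is the space of equivariant $U$-linear maps $B\to N$ carrying $1$ to $\eta$. Equivalently, it is the space of extensions of $\eta\colon U\to N$ along $j$. By Lemma \ref{lem:pushout}, restriction to $W$ identifies this space with the fibre of
\[
\Map_G(W,N)\to\Map_G(\ind\res W,N)\simeq\Map_H(W,N)
\]
over the composite $\ind\res W\to U\to N$. The adjoint of this composite is $c_T\circ f|_W$. So the induced map on vertical fibres is an equivalence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show that $\Phi$ preserves colimits. Sifted colimits of algebras and of pointed modules are computed on underlying objects, and $U$ preserves them by Theorem \ref{thm:FH}(1). Hence sifted colimits in $\Calc(\V)$ exist and are computed on the underlying objects of $Z$ and $N$. It follows that $\Phi$ preserves sifted colimits.

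Fix $T\in\Calc(\V)$ and put $F(B):=\Map(\Phi B,T)$. By Proposition \ref{prop:maps}, the functor $F\circ\Free$ takes colimits in $\V^{BG}$ to limits. In particular $F$ takes the initial algebra to a point, and the map
\[
F(B\sqcup B')\to F(B)\times F(B')
\]
is an equivalence when $B$ and $B'$ are free. In general, monadicity lets us write $B\simeq|B_\bullet|$ and $B'\simeq|B'_\bullet|$ with all $B_k$ and $B'_k$ free. Then $B\sqcup B'\simeq|B_\bullet\sqcup B'_\bullet|$. Since $F$ takes realisations to totalisations, the map above is an equivalence for all $B$ and $B'$.

Thus $\Phi$ preserves finite coproducts and sifted colimits, and hence all small colimits. Its source is presentable and its target is locally small, so it has a right adjoint $\Psi$ \cite[Remark 5.5.2.10]{HTT}. We have
\[
\Map_G(W,\Psi T)\simeq\Map(\Phi\Free(W),T),
\]
so the formula for $\Psi T$ follows from Proposition \ref{prop:maps} and the Yoneda lemma.

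Suppose that $T=(Z,N,\eta)$ is nondegenerate. Then the bottom map in Proposition \ref{prop:maps} is an equivalence for every $W$, and hence so is the top map. This says that the counit $\Phi\Psi T\to T$ is an equivalence on the module component. Both $\Phi\Psi T$ and $T$ are nondegenerate, so the counit is also an equivalence on the algebra component. Therefore every nondegenerate $T$ lies in the essential image of $\Phi$.

Finally take $T=\Phi B$. By the previous paragraph and the triangle identity, $\Phi$ sends the unit $B\to\Psi\Phi B$ to an equivalence. Since $\Phi$ is conservative, the unit is an equivalence, and $\Phi$ is fully faithful.
\end{proof}

\section{Calabi--Yau structures and operations on the centre}

We now show that a Calabi--Yau structure gives a nondegenerate pointed calculus, which proves Theorems \ref{thm:A} and \ref{thm:C}. We then treat relative Calabi--Yau structures and sphere spaces.

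\subsection{The centre of a Calabi--Yau algebra}

Let $A\in\fAlg_n(\V)$, and let $Z\in\Alg_{n,1}(\V)$ act on $A$ through $a\colon Z\otimes A\to A$. By Theorem \ref{thm:FH}(1), the object $\int_{S^n}A$ is an equivariant left $U(Z)$-module.

\begin{lemma}\label{lem:cap}
Under excision, the composite
\[
Z\otimes\int_{S^n}A\xrightarrow{\,e\,}U(Z)\otimes\int_{S^n}A\to\int_{S^n}A
\]
is identified with $1\otimes a\colon A_-\otimes_R(Z\otimes A_+)\to A_-\otimes_RA_+$.
\end{lemma}
\begin{proof}
For $C\in\fAlg_n(\V)$, let $\mathbf b(C)=(C_-,R_C,C_+)$ be the triple of a right module, an algebra and a left module that appears in excision. This triple is a symmetric monoidal functor of $C$. The relative tensor product is a symmetric monoidal functor of such triples.

The units of $Z$ give a map $(\one,\one,Z_+)\to\mathbf b(Z)$, which induces $e\colon Z\to\int_{S^n}Z$ on relative tensor products. The composite in the statement is therefore induced by
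\[
(A_-,R,Z\otimes A_+)\to\mathbf b(Z)\otimes\mathbf b(A)\simeq\mathbf b(Z\otimes A)\xrightarrow{\mathbf b(a)}\mathbf b(A).
\]
Since the action is unital, this map is the identity on the first two entries. On the third entry it is $a$.
\end{proof}

We also need to exchange left and right modules. For $Z\in\Alg_{n,1}(\V)$, let $Z^\op$ be its opposite as an associative algebra, so that $U(Z^\op)\simeq U(Z)^\op$. Reversing orientations is an involution $B\mapsto\overline B$ of $\fAlg_d(\V)$, which we take to be the identity in the unoriented case. The reflection $t\mapsto1-t$ of $(0,1)$ gives a natural equivalence
\begin{equation}\label{eq:mirror}
r\overline B\simeq(rB)^\op.
\end{equation}
The underlying $G$-object of $\overline B$ is that of $B$, with the action conjugated by a reflection.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $Z=Z(A)$. Suppose first that $\eta$ is a left Calabi--Yau structure, and consider the pointed calculus
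\[
T:=\Bigl(Z,\ L^{-1}\otimes\int_{S^n}A,\ \eta\Bigr).
\]
By Lemma \ref{lem:cap}, the map $L\otimes c_T$ is the composite
\[
L\otimes Z\to L\otimes\Hom_R(A_+,A_+)\to A_-\otimes_RA_+,
\]
where the second map is $f\mapsto(1\otimes f)\eta$. The first map is an equivalence by Theorem \ref{thm:centre}. The second is an equivalence by Definition \ref{defn:CY}, applied to $P=A_+$. So $T$ is nondegenerate. By Theorem \ref{thm:B}, the framed algebra $\fZ(A):=\Psi T$ satisfies $\Phi\fZ(A)\simeq T$, which is the claim.

Suppose now that $\tau$ is a right Calabi--Yau structure. Then $N:=\Hom(\int_{S^n}A,L)$ is an equivariant right $U(Z)$-module, so $T:=(Z^\op,N,\tau)$ is a pointed calculus. Its cap product sends $z$ to $\tau(z\cdot-)$. By Lemma \ref{lem:cap}, this is the composite
\[
Z\to\Hom_R(A_+,A_+)\to\Hom_R(A_+,\Hom(A_-,L))\simeq\Hom(A_-\otimes_RA_+,L).
\]
Here the second map is composition with the $R$-linear adjoint of $\tau$. The two maps are equivalences by Theorem \ref{thm:centre} and Definition \ref{defn:CY}. Hence $\Phi\Psi T\simeq T$ by Theorem \ref{thm:B}. We put $\fZ(A):=\overline{\Psi T}$ and conclude by \eqref{eq:mirror}.
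\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $T$ be as in the previous proof. In the left case we have $\Map(B,\fZ(A))\simeq\Map(\Phi B,T)$. A point of this space is a map $rB\to Z(A)$ together with a pointed equivariant $U(rB)$-linear map $B\to L^{-1}\otimes\int_{S^n}A$. By \eqref{eq:actions}, the first datum is an action of $rB$ on $A$. Tensoring the second datum with $L$ gives the claim.

In the right case we have $\Map(B,\fZ(A))\simeq\Map(\Phi\overline B,T)$. By \eqref{eq:mirror} and \eqref{eq:actions}, a point of this space is an action of $rB$ on $A$ together with a pointed map of equivariant right $U(rB)$-modules $\overline B\to\Hom(\int_{S^n}A,L)$. By adjunction, the latter is an extension of $\tau$ to $\overline B\otimes_{U(rB)}\int_{S^n}A$.
\end{proof}

\subsection{Relative structures and sphere spaces}

Assume that $\V$ is stable, and let $A'\to A$ be a map of framed $\E_n$-algebras. We regard it as a framed $\E_n$-algebra $\mathbf A$ in $\mathrm{Fun}([1],\V)$, with the pointwise tensor product. Write $\mathbf R=(R'\to R)$ for its value on the collar of the equator.

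The centre of $\mathbf A$ is an arrow in $\Alg_{n,1}(\V)$, and we let $Z(A,A')$ be its source. Evaluation at the source is right adjoint to the constant diagram functor. So by Theorem \ref{thm:centre}, the algebra $Z(A,A')$ acts on $\mathbf A$, and this action identifies it with the $\V$-valued endomorphism object $\Hom_{\mathbf R}(\mathbf A_+,\mathbf A_+)$.

The next definition is modelled on Poincar\'e--Lefschetz duality and on \cite{BD}.

\begin{definition}
A \emph{relative left Calabi--Yau structure} on $A'\to A$ is an equivariant map
\[
\eta\colon L\to\cofib\Bigl(\int_{S^n}A'\to\int_{S^n}A\Bigr)
\]
such that, for every left $\mathbf R$-module $\mathbf P=(P'\to P)$, the induced map
\[
L\otimes\Hom_{\mathbf R}(\mathbf A_+,\mathbf P)\to\cofib(A'_-\otimes_{R'}P'\to A_-\otimes_RP)
\]
is an equivalence.
\end{definition}

\begin{theorem}\label{thm:relative}
A relative left Calabi--Yau structure lifts $Z(A,A')$ to a framed $\E_{n+1}$-algebra. Its underlying $G$-object is $N:=L^{-1}\otimes\cofib(\int_{S^n}A'\to\int_{S^n}A)$.
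\end{theorem}
\begin{proof}
Put $Z=Z(A,A')$. The map $\int_{S^n}A'\to\int_{S^n}A$ is a map of equivariant $U(Z)$-modules, so $T=(Z,N,\eta)$ is a pointed calculus. Apply Lemma \ref{lem:cap} in $\mathrm{Fun}([1],\V)$ and take cofibres. This identifies $L\otimes c_T$ with the map in the definition for $\mathbf P=\mathbf A_+$. So $T$ is nondegenerate, and Theorem \ref{thm:B} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
We work with $G=O(n+1)$ and with $\V$ the $\infty$-category of $k$-modules. Compactly supported maps define a framed $\E_n$-algebra $A(O):=k\otimes\Map_c(O,X)$, with underlying $\E_n$-algebra $k\otimes\Omega^nX$. Nonabelian Poincar\'e duality \cite[Theorem 5.5.6.6]{HA} gives
\[
\int_MA\simeq k\otimes\Map_c(M,X),
\]
naturally in $M$. Let $L=\Sigma^mk$ with the trivial action. The fundamental class and the inclusion of the constant maps give an equivariant map
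\[
\eta\colon L\to k\otimes X\to k\otimes\Map(S^n,X).
\]

Put $Y:=\Map(S^{n-1},X)$, and let $i\colon X\to Y$ be the inclusion of the constant maps. The space $Y$ is connected and $R\simeq k\otimes\Omega Y$, so $R$-modules are local systems of $k$-modules on $Y$. The module $A_+$ consists of the chains on the fibre of $i$ with the monodromy action, so it corresponds to $i_!k$. The same holds for $A_-$. Hence, for a local system $P$,
\[
\Hom_R(A_+,P)\simeq\lim_Xi^*P,\qquad A_-\otimes_RP\simeq\colim_Xi^*P.
\]

Excision corresponds to the equivalence $\Map(S^n,X)\simeq X\times_YX$, and the constant maps correspond to the diagonal. On chains, the diagonal is obtained by applying $\colim_X$ to the unit $k\to i^*i_!k$. The map in Definition \ref{defn:CY} therefore sends a section $s\colon k\to i^*P$ to the image of the fundamental class under $\colim_Xs$. This is the cap product with the fundamental class, and it is an equivalence by Poincar\'e duality. So $\eta$ is a left Calabi--Yau structure, and Theorem \ref{thm:A} applies.
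\end{proof}

\end{document}
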